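# The sharp bound 1 − L/β for the spectral dimension of Jacobi operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Yang and Zhang proved that β-almost periodic, possibly singular, Jacobi operators have spectral dimension at least $1-C/\beta$, with a large constant $C$. For quasiperiodic operators with Lipschitz coefficients we obtain the optimal bound $1-L(E)/\beta$, where $L$ is the Lyapunov exponent. It follows from a sharpened form of their general theorem. For analytic coefficients we also prove an upper bound, which matches the lower bound when the acceleration is one. For the supercritical almost Mathieu and extended Harper operators, every irrational frequency and almost every phase, the spectral dimension, the packing dimension and all upper transport exponents therefore equal $(1-L/\beta)_+$.

## 1. Introduction

### Setting

Consider
$$(Hu)_n=w_nu_{n+1}+\bar w_{n-1}u_{n-1}+v_nu_n$$
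on $\ell^2(\mathbb Z)$, with bounded $w_n\ne0$ and bounded real $v_n$. Write $H_I$ for its restriction to an interval $I$. Let $\mu_j$ be the spectral measure of $\delta_j$, let $\mu=\mu_0+\mu_1$, and let $M(z)=\int(x-z)^{-1}d\mu(x)$. Put
$$d(E)=\limsup_{\varepsilon\to0}\frac{\ln\mu([E-\varepsilon,E+\varepsilon])}{\ln\varepsilon},\qquad d^*(E)=\limsup_{\varepsilon\to0}\frac{\ln(\varepsilon|M(E+i\varepsilon)|)}{\ln\varepsilon}.$$
The $\mu$-essential infimum and supremum of $d$ are the packing dimensions $\dim_P^-\mu$ and $\dim_P^+\mu$. The spectral dimension $\dim_{\rm spe}\mu$ of [JZ, HYZ] is the essential infimum of $d^*$. Lemma 5 shows that $d=d^*$ $\mu$-a.e., so all our results on $d$ apply to both notions.

The upper transport exponent of order $p>0$ is
$$\mathcal T^+(p)=\limsup_{T\to\infty}\frac1{p\ln T}\ln\Big(\frac2T\int_0^\infty e^{-2t/T}\sum_n|n|^p|\langle\delta_n,e^{-itH}\delta_0\rangle|^2dt\Big).$$

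In the quasiperiodic case, $v_n=v(\theta+n\alpha)$ and $w_n=w(\theta+n\alpha)$. Here $\alpha$ is irrational with convergents $p_n/q_n$, and $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$. We assume $\chi_0:=\int_{\mathbb T}\ln|w|>-\infty$ and put $b=|w|^2$. Let $\chi(z)$ be the Lyapunov exponent of
$$D^z(x)=\begin{pmatrix}z-v(x)&-1\\ b(x)&0\end{pmatrix}$$
over the rotation by $\alpha$. The usual Lyapunov exponent is $L=\chi-\chi_0$.

For analytic $v,w$, let $\chi(z,h)$ be the exponent of $D^z(\cdot+ih)$, which is convex in $h$. Avila's acceleration [A] is $\omega(E)=\frac1{2\pi}\partial_h\chi(E,0+)$. Set
$$k(E)=\max(1,\lfloor\omega(E)\rfloor).$$
We use the conventions $L/\infty=0$, and $L/0=\infty$ for $L>0$.

### Previous results

* Jitomirskaya and Zhang [JZ] proved $\dim_{\rm spe}\mu\ge1-C/\beta$ for β-almost periodic Schrödinger operators. Han, Yang and Zhang [HYZ, Theorem 2.1] extended this to singular Jacobi operators. In the notation of Theorem 1 below, their constant is $300(1+1/\delta)\max(\Lambda,\Lambda_0)$. For analytic operators with $L>0$, both papers also prove $\dim_{\rm spe}\mu\le(1+c/\beta)^{-1}$ with a small $c>0$.
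* Haeming [H] proved $\mathcal T^+(p)\ge1-3\min L/\beta$, when this exceeds $1/2$, for Lipschitz Schrödinger operators with continuous $L$.
* For the almost Mathieu operator, the transition from singular continuous to point spectrum occurs at $L=\beta$ [AYZ, JL]. Jitomirskaya, Liu and Tcheremchantsev [JLT] proved $\dim_P^+\mu\le2(1-L/\beta)_+$ for $\alpha$-Diophantine phases, and remarked that the factor 2 may not be sharp. Levi [Le] proved the same bound for monotone potentials.

To my knowledge, neither the dimensions nor the transport exponents had been determined for $0<L<\beta<\infty$, even for the almost Mathieu operator. The lower bounds above say nothing near $L=\beta$.

### New results

**Theorem 1.** Let $\beta,\delta>0$, and let $\Lambda,\Lambda_0\in\mathbb R$ satisfy $\Gamma:=\Lambda+\Lambda_0<\beta$. Suppose that for infinitely many $q$,
$$\max_{|m|\le e^{\delta\beta q}}\max\big(|w_{m+q}-w_m|,|v_{m+q}-v_m|\big)\le e^{-\beta q},\qquad |w_0\cdots w_{q-1}|\ge e^{-\Lambda q}.$$
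Then for $\mu$-a.e. $E$ such that $\sup_Ie^{-\Lambda_0|I|}|\det(E-H_I)|<\infty$, the supremum being over finite intervals,
$$d(E)\ge1-\frac{\Gamma}{\min(\beta,\ \Gamma+\delta\beta)}.$$

The choice $\Lambda_0=\ln(2\|H\|)$ is admissible on the whole spectrum, as is the growth constant $\Lambda_0$ of [HYZ]. The hypotheses are weaker than theirs: we bound one product of the $w_n$ from below, rather than exponentially many. For $\delta\ge1-\Gamma/\beta$ the bound is $1-\Gamma/\beta$, and it is optimal (Section 7).

We use two full-measure conditions on the phase.

* **(P)** $w(\theta+j\alpha)\neq0$ for all $j$, and $\frac1n\sum_{j=0}^{n-1}\ln|w(\theta+j\alpha)|\to\chi_0$.
* **(N)** $|m|^{-1}\ln\|2\theta+m\alpha\|_{\mathbb T}\to0$ as $|m|\to\infty$.

Condition (P) holds for all $\theta$ if $w$ is continuous and has no zeros. Condition (N) holds for all $\alpha$-Diophantine phases.

**Theorem 2.** Let $v,w$ be Lipschitz, let $\beta(\alpha)>0$, and let $\theta$ satisfy (P). Then
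$$d(E)\ge1-L(E)/\beta(\alpha)\quad\text{for $\mu$-a.e. }E.$$
For piecewise Lipschitz $v,w$, the same holds for a.e. $\theta$.

Beyond $\ln|w|\in L^1$, nothing is assumed about the zeros of $w$. This answers the question on absence of point spectrum and full spectral dimension posed after [HYZ, Corollary 2.2].

Call the model *symmetric* if $v(-x)=v(x)$ and $b(-x-\alpha)=b(x)$.

**Theorem 3.** Let $v,w$ be analytic, let $\alpha$ be any irrational, and write $\beta=\beta(\alpha)$. For a.e. $\theta$ and $\mu$-a.e. $E$ with $L(E)>0$,
$$\Big(1-\frac{L(E)}{\beta}\Big)_+\le d(E)\le\Big(1-\frac{L(E)}{k(E)\beta}\Big)_+.$$
If $L>0$ on the spectrum $\Sigma$, then for a.e. $\theta$ and all $p>0$,
$$\max_\Sigma\Big(1-\frac L\beta\Big)_+\le\mathcal T^+(p)\le\sup_\Sigma\Big(1-\frac L{k\beta}\Big)_+.$$
If the model is symmetric and $k=1$ at the energies concerned, these statements hold for every $\theta$ satisfying (P) and (N).

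The extended Harper model has $v(x)=2\cos2\pi x$ and
$$w(x)=\lambda_1e^{-2\pi i(x+\alpha/2)}+\lambda_2+\lambda_3e^{2\pi i(x+\alpha/2)},\qquad\lambda_1,\lambda_3\ge0,\ \lambda_2>0.$$
Its Lyapunov exponent is an explicit constant $L$ on $\Sigma$ [JM].

**Corollary 4.** For the extended Harper model, unless $L=\beta(\alpha)=0$,
$$\dim_{\rm spe}\mu=\dim_P^\pm\mu=\mathcal T^+(p)=\big(1-L/\beta(\alpha)\big)_+$$
for all $p>0$ and all $\theta$ satisfying (P) and (N). For the almost Mathieu operator ($w=1$, $v=2\lambda\cos2\pi x$, $\lambda>1$), the common value is $(1-\ln\lambda/\beta(\alpha))_+$ for all $\theta$ satisfying (N).

We do not claim that Theorem 1 is optimal for $\delta<1-\Gamma/\beta$. We also prove no upper bound at resonant phases, where the spectral transition itself can move [Li].

## 2. Preliminaries

A diagonal unitary replaces $w_n$ by $a_n=|w_n|$, and we make this replacement. Constants $C,c>0$ may change from line to line. Write $G(m,n;z)$ for the Green function. We use the following known facts.

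**(F1) Measures.** One has $d\le1$ $\mu$-a.e. If $\mu'\ll\mu$, the local exponents $d$ of $\mu'$ and $\mu$ agree $\mu'$-a.e., by differentiation of measures. On a set of upper box dimension at most $\gamma$, one has $d\le\gamma$ $\mu$-a.e.

**(F2) Combes–Thomas estimate.** With $r=\operatorname{dist}(z,\sigma(H))$, one has $|G(m,n;z)|\le Cr^{-1}e^{-c\min(r,1)|m-n|}$.

**(F3) Floquet theory [T].** For a $q$-periodic Jacobi matrix with discriminant $\Delta$, the spectrum is $\Delta^{-1}([-2,2])$, and all $2q$ roots of $\Delta^2-4$ are real. The roots of $\Delta$ are simple. They are the eigenvalues of the Hermitian Floquet matrix with multiplier $i$.

**(F4) Uniform upper bounds [F].** A piecewise continuous cocycle $(\alpha,A)$ with irrational $\alpha$ and finite exponent $\chi$ satisfies $\sup_x\|A_n(x)\|\le C_\xi e^{(\chi+\xi)n}$ for every $\xi>0$. Indeed, fix a large $m$ and truncate $\ln\|A_m\|$ from below. The result is Riemann integrable, so its Birkhoff averages converge uniformly. For continuous $A$ the bound persists under small uniform perturbations of $(\alpha,A)$, since it suffices to check one large $n$.

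**(F5) Continuity [AJS, Theorem 1.5].** The exponent $\lim\frac1n\int\ln\|A_n\|$ of an analytic, possibly singular, cocycle is jointly continuous in $(\alpha,A)$ at every point with irrational $\alpha$. The approximating frequencies may be rational.

**(F6) Transport.** One has $\dim_P^+\mu_0\le\mathcal T^+(p)\le1$. The first inequality is from [GS].

**Lemma 5.** For every finite compactly supported measure, $d=d^*$ almost everywhere.

*Proof.* Since $\mu([E-\varepsilon,E+\varepsilon])\le2\varepsilon|M(E+i\varepsilon)|$, we have $d^*\le d$.

Let $X$ be the set of $E\in\operatorname{supp}\mu$ with $\varepsilon|M(E+i\varepsilon)|\ge\varepsilon^\gamma$ for all $\varepsilon<\varepsilon_0$. The function $E\mapsto\int|x-E-i\varepsilon|^{-1}d\mu(x)$ is at least $\varepsilon^{\gamma-1}/2$ on the $\varepsilon$-neighbourhood of $X$. Its integral over a bounded interval is $O(\ln(1/\varepsilon))$. So that neighbourhood has length $O(\varepsilon^{1-\gamma}\ln(1/\varepsilon))$, and $X$ has upper box dimension at most $\gamma$. By (F1), $d\le\gamma$ a.e. on $X$. Taking rational $\gamma$ and $\varepsilon_0$ gives $d\le d^*$ a.e. ∎

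### Weyl solutions

For a finite interval $I$, put
$$D_I(z)=\prod_{n\in I}\begin{pmatrix}z-v_n&-1\\a_n^2&0\end{pmatrix},\qquad a_I=\prod_{n\in I}a_n,\qquad T_I=D_I/a_I,$$
with larger indices on the left. Then $\det T_I=1$, and $T_I$ propagates the vector $(u_n,a_{n-1}u_{n-1})$ along solutions of $Hu=zu$.

Let $z=E+iy$ with $y>0$. The solutions $u^\pm$ that are square summable at $\pm\infty$ vanish nowhere. Normalize $u^+_n=G(n,0;z)$ for $n\ge0$, and set
$$g_n=G(n,n;z),\quad r_n^\pm=\frac{a_{n-1}u^\pm_{n-1}}{u_n^\pm},\quad\tilde r_n=z-v_n-r_n^-,\quad\Phi_n=\sum_{j\ge n}|u_j^+|^2.$$
The eigenvalue equation gives
$$r_n^+=\frac{-1}{G_{[n,\infty)}(n,n)},\quad\tilde r_n=\frac{-1}{G_{(-\infty,n]}(n,n)},\quad g_n=\frac1{r_n^--r_n^+},\quad\operatorname{Im}r_n^+=\frac{y\Phi_n}{|u_n^+|^2}.$$
Both $\operatorname{Im}r_n^+$ and $\operatorname{Im}\tilde r_n$ are at least $y$, and $\operatorname{Im}(r_n^+-r_n^-)=\operatorname{Im}r_n^++\operatorname{Im}\tilde r_n-y$. Hence
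$$|g_n|\max(\operatorname{Im}r_n^+,\operatorname{Im}\tilde r_n)\le1,\qquad\Phi_{n+1}\le(1-y|g_n|)\Phi_n.\tag{1}$$
For bounded $z$ we also have
$$|r_n^\pm|\le C/y,\qquad cy\le|g_n|\le1/y,\qquad\Phi_n\le Cy^{-2}|u_n^+|^2,\qquad\Phi_0\le y^{-2}.\tag{2}$$
Finally,
$$T_{[j,l)}=R_l\begin{pmatrix}\lambda_+&0\\0&\lambda_-\end{pmatrix}R_j^{-1},\qquad R_n=\begin{pmatrix}1&1\\r_n^+&r_n^-\end{pmatrix},\qquad\lambda_\pm=\frac{u_l^\pm}{u_j^\pm}.\tag{3}$$
Every estimate for $\Phi_n$ has a mirror image for $\sum_{j\le n}|u_j^-|^2$, with the same proof. We write out only the right-hand versions.

## 3. The key estimate

A direct comparison with a periodic operator loses a factor, because errors accumulate over many periods. We compare $H$ with its own translate instead.

**Lemma 6.** Suppose $|a_{n+q}-a_n|\le\eta$ and $|v_{n+q}-v_n|\le\eta$ for all $n$. Let $T=T_{[0,q)}(z)$, $\Delta=\operatorname{tr}T$ and $Q=|\Delta^2-4|$. There are absolute constants $C_0,C$ such that $y\min(1,Q)\ge C_0\eta$ implies
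$$C^{-1}\frac{|T_{12}|}{\sqrt Q}\le|g_0|\le C\frac{|T_{12}|}{\sqrt Q},\qquad y|g_0|\le C\sqrt Q.$$

*Proof.* Put $\tau=3\eta/y$, which is small if $C_0$ is large. Let $A,B$ be self-adjoint with $\|A-B\|\le3\eta$, and let $f_A=-1/\langle\varphi,(A-z)^{-1}\varphi\rangle$ for a unit vector $\varphi$. The resolvent identity and $y\|(A-z)^{-1}\varphi\|^2=\operatorname{Im}\langle\varphi,(A-z)^{-1}\varphi\rangle$ give
$$|f_A-f_B|\le\tau\sqrt{\operatorname{Im}f_A\operatorname{Im}f_B},\qquad\text{hence}\qquad|f_A-f_B|\le2\tau\operatorname{Im}f_A.$$
Apply this to the half-line restrictions of $H$ and of its translate by $q$. We get
$$|r_q^+-r_0^+|\le2\tau\operatorname{Im}r_0^+,\qquad|r_q^--r_0^-|\le2\tau\operatorname{Im}\tilde r_0+\eta\le3\tau\operatorname{Im}\tilde r_0.$$
By (1), the numbers $\zeta_\pm=g_0(r_q^\pm-r_0^\pm)$ satisfy $|\zeta_\pm|\le3\tau$. Direct multiplication gives
$$R_0^{-1}R_q=\begin{pmatrix}1-\zeta_+&-\zeta_-\\ \zeta_+&1+\zeta_-\end{pmatrix}.$$
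With $X=\lambda_--\lambda_+$, formula (3) yields
$$T_{12}=g_0X,\qquad\Delta=(1-\zeta_+)\lambda_++(1+\zeta_-)\lambda_-,\qquad\lambda_+\lambda_-=1+O(\tau).$$
In particular $|\lambda_+|^2+|\lambda_-|^2\le|X|^2+3$, so
$$\Delta^2-4=X^2+O(\tau)(1+|X|^2).$$
For large $C_0$ it follows that $|X|^2$ is comparable to $Q$. This proves the first assertion.

The second is trivial if $|X|>1$, since $y|g_0|\le1$. If $|X|\le1$, then $\lambda_+^2=\lambda_+\lambda_--\lambda_+X=1+O(\tau+|X|)$. By (1),
$$1-y|g_0|\ge\frac{\Phi_q}{\Phi_0}=|\lambda_+|^2\frac{\operatorname{Im}r_q^+}{\operatorname{Im}r_0^+}\ge1-C(\tau+|X|)\ge1-C\sqrt Q.\qquad∎$$

## 4. The lower bounds

### Proof of Theorem 1

The proof is unaffected by halving the window or the lower bound on the product. Since $a_q/a_0\to1$, it also applies to $H$ shifted by one site. By (F1) it therefore suffices to treat $\mu_0$.

By countable exhaustion, we may restrict to a nonempty set $S\subset\sigma(H)$ on which $|\det(E-H_I)|\le Ce^{\Lambda_0|I|}$ with one constant $C$. Up to sign and a factor $a_n^2$, the entries of $D_I$ are such determinants, for $I$ with at most its endpoints removed. Also $\det D_I=a_I^2$. Thus
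$$a_I\le\|D_I(E)\|\le Ce^{\Lambda_0|I|}\qquad(E\in S).\tag{4}$$
In particular $\Gamma\ge0$.

Fix $0<\nu<\min(\beta-\Gamma,\delta\beta)$. For a large $q$ as in the theorem, put
$$K=\lceil e^{\nu q}\rceil,\qquad\varepsilon=e^{-(\nu+\Gamma)q},\qquad y_1=q^2/K.$$
Let $H'$ have the coefficients of $H$ for $|n|\le(K+1)q$, continued $q$-periodically on each side. Primes refer to $H'$. Lemma 6 applies to $H'$ and all its translates, with $\eta=e^{-\beta q}$.

The matrix $T=T_{[0,q)}$ is the same for $H$ and $H'$. By (F3), the function $Q(z)=|\Delta(z)^2-4|$ is a constant multiple of $\prod_{i=1}^{2q}|z-E_i|$ with real $E_i$. Hence $Q(E+iy)$ increases with $y$.

**Step 1: comparison of blocks.** Let $E\in S$ and $\varepsilon\le y\le y_1$, and suppose $Q(E+iy)\ge q^{-8}$. Expanding in powers of $y$ gives $\|D_I(E+iy)\|\le C(e^{\Lambda_0}+Cy)^{|I|}$. So (4) persists at $E+iy$ for $|I|\le q$.

For $|j|\le K$, the coefficients on $I_j=[jq,(j+1)q)$ differ from those on $I_0$ by at most $Ke^{-\beta q}$. Telescoping gives
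$$\|D_{I_j}-D_{I_0}\|+|a_{I_j}-a_{I_0}|\le CqKe^{(\Lambda_0-\beta)q}\le e^{-cq}a_{I_0}.$$
Therefore $T_{I_j}=(1+O(e^{-cq}))T+O(e^{-cq})$, where the first factor is a scalar. As $Q\ge q^{-8}$, the quantity $|(\operatorname{tr}T_{I_j})^2-4|$ is comparable to $Q$. Since $\varepsilon/\eta$ is exponentially large, Lemma 6 applies at the sites $0$ and $jq$. It gives
$$|g'_{jq}|\ge c|g_0'|-e^{-cq}\qquad(|j|\le K).\tag{5}$$

**Step 2: return to $H$.** We claim that if $E\in S$, $y\ge\varepsilon$ and $Q(E+iy)\ge q^{-8}$, then
$$y\operatorname{Im}g_0(E+iy)\le y|g_0'(E+iy)|+2y_1.\tag{6}$$
Let $y_*$ be the least $t\ge y$ with $t\max(1,|g_0'(E+it)|)\ge y_1$, and put $z_*=E+iy_*$. Then $Q(z_*)\ge q^{-8}$ and
$$y_*|g_0'(z_*)|\le\max\big(y|g_0'(E+iy)|,\,y_1\big).$$
We next show that
$$\sum_{|n|\ge Kq}|G'(n,0;z_*)|^2\le e^{-cq^2}.$$
If $y_*\ge y_1$, this follows from (F2). Otherwise $|g_0'(z_*)|>1$ and $y_*|g_0'(z_*)|\ge q^2/K$. Then (5) and (1), used at the sites $jq$, bound the sum by $2y_*^{-2}(1-cq^2/K)^K$, which suffices.

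The resolvent identity now gives $y_*|g_0(z_*)-g_0'(z_*)|\le Ce^{-cq^2}\le y_1$. Since $y\operatorname{Im}g_0(E+iy)$ is nondecreasing in $y$, (6) follows.

**Step 3: band edges carry little mass.** We use the elementary bound
$$\mu_0([E-Ry,E+Ry])\le(1+R^2)\,y\operatorname{Im}g_0(E+iy).\tag{7}$$
Let $B_q=\{E\in S:Q(E+i\varepsilon)<q^{-8}\}$. For $E\in B_q$, choose $y>\varepsilon$ with $Q(E+iy)=2q^{-8}$. By (6) and the second assertion of Lemma 6, $y\operatorname{Im}g_0(E+iy)\le Cq^{-4}$.

Some root $E_i$ satisfies $|E-E_i|\le2\sqrt q\,y$. Otherwise we would have
$$4<\frac{Q(E+iy)^2}{Q(E+i\varepsilon)^2}\le\Big(1+\frac1{4q}\Big)^{2q}<2.$$
By (7) with $R=4\sqrt q$, the closed interval with centre $E_i$ and radius $|E-E_i|$ has $\mu_0$-measure at most $Cq^{-3}$. For fixed $i$ these intervals are nested, so their union obeys the same bound. Summing over $i$ gives $\mu_0(B_q)\le Cq^{-2}$.

**Step 4: conclusion.** By Borel–Cantelli, $\mu_0$-a.e. $E\in S$ lies outside $B_q$ for all large $q$ in our sequence. We have $|T_{12}(E+i\varepsilon)|\le Ce^{\Gamma q}$. For such $E$, (6), (7) and Lemma 6 give
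$$\mu_0([E-\varepsilon,E+\varepsilon])\le Cq^4\varepsilon e^{\Gamma q}+4y_1\le Cq^4e^{-\nu q}.$$
Hence $d(E)\ge\nu/(\nu+\Gamma)$ almost everywhere on $S$. Let $\nu$ increase to $\min(\beta-\Gamma,\delta\beta)$. ∎

### Proof of Theorem 2

Take rationals $0<\beta'<\beta''<\beta(\alpha)$, $\Lambda>-\chi_0$ and $\Lambda_0$, with $\Lambda+\Lambda_0<\beta'$. Infinitely many $q$ satisfy $\|q\alpha\|_{\mathbb T}\le e^{-\beta''q}$. For Lipschitz $v,w$, the repetition hypothesis of Theorem 1 then holds with exponent $\beta'$ and $\delta=1$.

For piecewise Lipschitz functions, it can fail only if some $\theta+m\alpha$ with $|m|\le e^{\beta'q}$ lies within $e^{-\beta''q}$ of a discontinuity. For a.e. $\theta$ this happens for finitely many $q$, by Borel–Cantelli.

The product hypothesis follows from (P). The determinant hypothesis holds whenever $\chi(E)<\Lambda_0$, by (F4). So $d(E)\ge1-(\Lambda+\Lambda_0)/\beta'$ for $\mu$-a.e. such $E$. Varying the rational parameters proves the theorem. ∎

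## 5. Periodic approximants

From now on $v,w$ are analytic and $\beta=\beta(\alpha)$. The upper bounds rest on the following statement.

**Proposition 7.** Suppose $\beta<\infty$ and $0<\gamma<1$. Let $E_0\in\mathbb R$ and $k=k(E_0)$ satisfy $L(E_0)>(1-\gamma)k\beta$. There is a compact interval $S$, with $E_0$ in its interior, such that for a.e. $\theta$ and every $R\in\mathbb N$,
$$\sup_{E\in S}\sum_{|m|\ge y^{-\gamma}}|G(m,0;E+iy)|^2=O(y^R)\qquad(y\to0).$$
In the symmetric case with $k=1$, this holds for every $\theta$ satisfying (P) and (N).

This section prepares the proof, which is completed in Section 6. By (F5) and $\omega(E_0)<k+1$, we can choose a small $h>0$, a number $\ell>(1-\gamma)\beta$, and compact intervals $S\subset\operatorname{int}S'$ around $E_0$, such that
$$L(E)>k\ell,\qquad\chi(E,h)<\chi(E)+2\pi(k+1)h\qquad(E\in S').\tag{8}$$

Write $q=q_n$, $\alpha_n=p_n/q_n$ and $\eta=|q_n\alpha-p_n|$. Then $1/(2q_{n+1})<\eta<1/q_{n+1}$. Let $\hat v$ and $\tilde b$ be the Fourier truncations of $v$ and $b$ at degree $q^3$, and put
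$$\hat b(x)=\tilde b\big(x+(\alpha_n-\alpha)/2\big)+e^{-q^2}.$$
For large $n$ we have $\hat b>0$. Also $(\hat v,\hat b)\to(v,b)$ uniformly on a fixed strip. Since $\beta<\infty$,
$$|\hat v-v|+\big|\hat b^{1/2}-|w|\big|\le C\eta\quad\text{on }\mathbb R.\tag{9}$$
The functions $\hat b^{1/2}$ are uniformly Lipschitz, by the inequality $(f')^2\le2f\sup|f''|$ for $f\ge0$.

Let $H^x$ be the $q$-periodic operator with coefficients $\hat v(x+i\alpha_n)$ and $\hat b(x+i\alpha_n)^{1/2}$, $i\in\mathbb Z$. For this operator put $F(z,x)=\operatorname{tr}D_{[0,q)}(z)$ and $a(x)=a_{[0,q)}$. Its discriminant is $\Delta(z,x)=F(z,x)/a(x)$.

The function $F$ is $1/q$-periodic in $x$, by cyclicity of the trace. By (F3),
$$F(z,x)=\prod_{j=1}^q(z-e_j(x)),\qquad e_1(x)<\dots<e_q(x).$$
The $e_j$ are real analytic and $1/q$-periodic. Their Lipschitz constants are bounded independently of $n$.

The Fourier argument in the next lemma follows [A, AJS]. See also [HS] for the link between acceleration and counting zeros.

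**Lemma 8.** Uniformly for $E\in S'$, as $n\to\infty$:

1. $\|F(E,\cdot)\|_\infty=e^{(\chi(E)+o(1))q}$ and $a(x)\le e^{(\chi_0+o(1))q}$. Also $|\partial_zF(z,x)|\le e^{(\chi(E)+o(1))q}$ for $|z-E|\le1/q$.
2. $F(E,\cdot)$ has at most $2k$ zeros in $[0,1/q)$.
3. $\sup_J|F(E,\cdot)|\ge|J|^{2k}e^{(\chi(E)-o(1))q}$ for every interval $J$ with $|J|\le1$.

*Proof.* The upper bounds in part 1 follow from (F4), compactness and Cauchy's estimate. At the frequency $\alpha_n$, the Lyapunov exponent is $1/q$ times the mean of the logarithm of the spectral radius of $D_{[0,q)}$. This radius is at most $|F|+a$. So (F5) gives $\|F\|_\infty+\|a\|_\infty\ge e^{(\chi(E)-o(1))q}$. As $\chi(E)>\chi_0+\ell$, part 1 follows.

Write $F(E,x)=\sum_mF_me^{2\pi imqx}$. Applying (F4) on $\operatorname{Im}x=h$ and using $F_{-m}=\overline{F_m}$ gives $|F_m|\le e^{(\chi(E,h)-2\pi|m|h+o(1))q}$. By (8),
$$|F_m|\le e^{-cq}e^{-2\pi hq(|m|-k-1)}\|F\|_\infty\qquad(|m|\ge k+1).\tag{10}$$
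Consider the functions $f(s)=F(E,s/q)/\|F\|_\infty$. By (10), any sequence of them with $n\to\infty$ has a subsequence converging uniformly on $|\operatorname{Im}s|\le1$. The limit is a trigonometric polynomial of degree at most $k$ and norm one. It has at most $2k$ zeros per period, counted with multiplicity. Hurwitz's theorem gives part 2.

The same compactness gives $\max_{0\le i\le2k}|f^{(i)}(s)|\ge c$ and $|f^{(2k+1)}(s)|\le C$ for all real $s$ and large $n$. Taylor's formula and equivalence of norms on polynomials of degree at most $2k$ give $\sup_J|f|\ge c|J|^{2k}$ for short intervals. After decreasing $c$, this holds for all $|J|\le1$. Part 3 follows. ∎

Fix a small $\xi>0$, to be specified in Section 6, and put
$$J=[\theta-e^{-\xi q},\theta+e^{-\xi q}],\qquad t=e^{-3k\xi q},\qquad\rho=te^{-2\xi q}.$$

**Lemma 9.** For a.e. $\theta$ and all large $n$,
$$\operatorname{dist}(e_j(\theta),S)\le t\quad\Longrightarrow\quad|e_j'|\ge t\ \text{ on }J.\tag{11}$$
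Suppose the model is symmetric, $k=1$ and (N) holds. Then for any fixed $c>0$, (11) holds for all large $n$ with $q_{n+1}\ge e^{cq}$.

*Proof.* Choose $t'\in[t,2t]$ different from all the numbers $|e_j'(0)|$. The two resultants
$$\operatorname{Res}_z(F,\ \partial_xF\pm t'\partial_zF)=\prod_j\partial_zF(e_j(x),x)\,(\pm t'-e_j'(x))$$
are nonzero trigonometric polynomials in $x$. By the Sylvester determinant, their degrees are $O(q^5)$. By Borel–Cantelli, for a.e. $\theta$ and large $n$, the interval $J$ contains none of their zeros. So for each $j$, either $|e_j'|>t'$ throughout $J$, or $|e_j'|<t'$ throughout $J$.

Suppose the second alternative holds and $|e_j(\theta)-E|\le t$ with $E\in S$. Then $|e_j-E|\le3t$ on $J$. Lemma 8(1) gives $|F(E,\cdot)|\le3te^{(\chi(E)+o(1))q}$ on $J$. This contradicts Lemma 8(3), and (11) follows.

Now consider the symmetric case. Here $\hat b(-x-\alpha_n)=\hat b(x)$, so $H^{-x}$ is the reflection of $H^x$. Hence $F$ is even in $x$.

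Let $j$ be as in (11), let $x\in J$, and put $E=e_j(x)\in S'$. Since $F(E,\cdot)$ has a zero, (10) with $k=1$ forces $|F_1|\ge\|F\|_\infty/5$. Using (10) and $|\sin m\phi|\le m|\sin\phi|$, we get
$$|\partial_xF(E,x)|\ge\|F\|_\infty|\sin2\pi qx|.$$
By Lemma 8(1), $|e_j'(x)|=|\partial_xF/\partial_zF|\ge e^{-o(q)}|\sin2\pi qx|$.

Choose $m\in[q,2q)$ with $\|2\theta+m\alpha_n\|_{\mathbb T}=\|2q\theta\|_{\mathbb T}/q$. Then (N) and $\eta\le e^{-cq}$ give
$$\|2q\theta\|_{\mathbb T}\ge\|2\theta+m\alpha\|_{\mathbb T}-2\eta\ge e^{-o(q)}.$$
So $|\sin2\pi qx|\ge e^{-o(q)}$ on $J$, which proves (11). ∎

Given $E\in S$, call an index $j$ *near* if $|e_j(\theta)-E|\le q\rho$.

**Lemma 10.** Suppose (11) holds and $n$ is large. There are at most $k$ near indices. Moreover, for $|x-\theta|\le\rho$ and $|z-E|\le\rho$,
$$|\Delta(z,x)|\ge e^{k\ell q}\rho^{2k}\prod_{j\text{ near}}|z-e_j(x)|.$$

*Proof.* If $j$ is near, then $e_j-E$ changes sign on $J$, by (11) and $te^{-\xi q}>q\rho$. Being periodic, it has at least two zeros per period. Different indices give different zeros of $F(E,\cdot)$. Lemma 8(2) proves the first claim.

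By Lemma 8(3), there is $x'$ with $|x'-\theta|\le\rho$ and $|F(E,x')|\ge\rho^{2k}e^{(\chi(E)-o(1))q}$. If $j$ is not near, the Lipschitz bound gives $|z-e_j(x)|\ge(1-C/q)|E-e_j(x')|$. If $j$ is near, then $|E-e_j(x')|\le1$. Hence
$$|F(z,x)|\ge c\,|F(E,x')|\prod_{j\text{ near}}|z-e_j(x)|.$$
Divide by $a(x)$ and use $\min_SL>k\ell$. ∎

## 6. Proof of Proposition 7

Fix $R$ and put $A=5/\gamma$. For small $y$, choose $n$ with
$$q_n^A\le1/y<q_{n+1}^A.$$
Then $N:=\lfloor y^{-\gamma}\rfloor\ge q^5$. Since $\beta<\infty$, we also have $1/y\le e^{Cq}$. We must show $\Phi_N(E+iy)=O(y^R)$, uniformly for $E\in S$.

**Step 1: the range $1/y\le e^{c_1q}$.** We use the large-norm argument of [JZ, HYZ] at complex energies, as in [DT].

By (F5), $\chi(z)\ge\chi_0+\ell$ for $z$ close to $S$. The $m$-step product $D_m^z(x)$ thus satisfies $\int\ln\|D_m^z\|\ge m(\chi_0+\ell)$. It is also bounded by $e^{Cm}$ on a fixed strip. So its norm is at least $e^{m(\chi_0+4\ell/5)}$ on a set of measure at least $c$.

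Truncate its Fourier series at degree $Cm$, with error at most $e^{m\chi_0}$. The set where the Hilbert–Schmidt norm of the truncation exceeds $e^{m(\chi_0+3\ell/5)}$ has measure at least $c$ and $O(m)$ components. Hence, for large $m$, we have $\|D_m^z\|\ge e^{m(\chi_0+\ell/2)}$ on an interval of length $c'/m$, where $0<c'\le1$.

Take $m=\lfloor c'q/4\rfloor$. Any $q$ consecutive orbit points meet every interval of length $4/q$. By (F4), $a_I\le e^{m(\chi_0+\ell/4)}$ when $|I|=m$. So there is $j\in[1,q]$ with
$$\|T_{[j,j+m)}(z)\|\ge e^{c_0q},$$
where $c_0>0$ is fixed.

In (3), with $l=j+m$, the bounds (2) give
$$\|R_l\|\,\|R_j^{-1}\|\le Cy^{-3},\qquad|\lambda_+|\le C/y,\qquad|\lambda_+\lambda_-|=|g_l/g_j|\in[cy^2,Cy^{-2}].$$
Therefore $|\lambda_+|+|\lambda_-|^{-1}\le Cy^{-7}e^{-c_0q}$. (The bound on $\lambda_-^{-1}$ is the one needed on the left half-line.) By (2),
$$\Phi_N\le\Phi_l\le Cy^{-18}e^{-2c_0q}.$$
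This is $O(y^R)$ if $1/y\le e^{c_1q}$, where $c_1=c_0/(R+18)$.

**Step 2: parameters for the remaining range.** Assume $1/y>e^{c_1q}$ and write $\eta=e^{-\beta_nq}$. Then $c_1/A\le\beta_n\le\beta+o(1)$. Put
$$\sigma=\min(\ell,\beta_n),\qquad s=\rho^{-3}e^{-\sigma q},\qquad N_0=\Big\lfloor\frac{qs}{\rho\eta}\Big\rfloor\ge\rho^{-4}.$$
For large $n$, the quantity
$$\sigma-(1-\gamma)\beta_n=\min\big(\ell-(1-\gamma)\beta_n,\ \gamma\beta_n\big)$$
is bounded below by a positive constant independent of $\xi$. Moreover,
$$\frac1q\ln\Big(s^{-1}N_0^{-(1-\gamma)/\gamma}\Big)=\frac{\sigma-(1-\gamma)\beta_n}{\gamma}+O(\xi)+o(1).$$
We can therefore fix $\xi$ so small that, for large $n$,
$$y\le\rho/2,\qquad s\le\rho^2,\qquad N_0^{-(1-\gamma)/\gamma}\ge2q^5s.\tag{12}$$
Let $\theta$ satisfy (P) and the conclusion of Lemma 9 for this $\xi$. Only countably many values of $\xi$ are needed as $R$ varies.

**Step 3: decay across one box.** For $|m|\le N_0$, put $x_m=\theta+m(\alpha-\alpha_n)$. Then $|x_m-\theta|\le s/\rho\le\rho$. Let $z$ be $E+iy$ or $E+is$. Call $m$ *good for $z$* if $|z-e_j(x_m)|\ge s$ for all near $j$. We claim that for good $m$,
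$$\Phi_m(z)\le e^{-q^2/2}\,\Phi_{m-2q^3}(z).\tag{13}$$

By Lemma 10, $|\Delta(z',x_m)|\ge(2\rho)^{-k}\ge4$ whenever $|z'-z|\le s/2$. So $z$ is at distance at least $s/2$ from the spectrum of $H^{x_m}$. Also the smaller Floquet multiplier at $z$ has modulus less than $1/e$. The Green function $\hat G$ of $H^{x_m}$ therefore satisfies
$$|\hat G(i,j;z)|\le Cs^{-1}e^{-|i-j|/q}.$$
In the norm $\|\varphi\|_*=\sup_ie^{-|i-m|/(2q)}|\varphi_i|$, the operator $\hat G$ has norm at most $Cq/s$.

Let $\varphi$ be $u^+$ cut off to $[m-q^3,m+q^3]$. Then
$$\varphi=\hat G\big[(H^{x_m}-H)\varphi+(H-z)\varphi\big].$$
Since $x_m+i\alpha_n-(\theta+i\alpha)=(m-i)(\alpha-\alpha_n)$, (9) gives
$$\|(H^{x_m}-H)\varphi\|_*\le Cq^2\eta\|\varphi\|_*.$$
The vector $(H-z)\varphi$ is supported at the ends of the box, so
$$\|(H-z)\varphi\|_*\le Ce^{-q^2/2}\Phi_{m-2q^3}^{1/2}.$$
As $q^3\eta/s\le q^3\rho^3\to0$, the first term can be absorbed. This gives
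$$|u_m^+|\le Cqs^{-1}e^{-q^2/2}\Phi_{m-2q^3}^{1/2}.$$
Now (13) follows from (2), because $1/y$ and $1/s$ are at most $e^{Cq}$.

**Step 4: the case $N\ge N_0$.** The points $x_m$ have spacing $\eta/q$. By (11), for each near $j$ the number of $m$ with $|e_j(x_m)-E|<s$ is at most $1+2qs/(t\eta)=o(N_0)$. There are at most $k$ near indices. So some $m\in[N_0/2,N_0]$ is good for $E+iy$. By (13),
$$\Phi_N\le\Phi_m\le y^{-2}e^{-q^2/2}=O(y^R).$$

**Step 5: the case $N<N_0$.** Put $y'=\max(y,s)$. Every $m\in[0,N]$ is good for $E+iy'$, since the $e_j$ are real. Iterating (13) gives
$$|G(N,0;E+iy')|\le\frac1{y'}e^{-N/(10q)}.$$
The function $G(N,0;z)$ has no zeros in the upper half-plane. So
$$U(z)=-\ln\Big(\frac y2|G(N,0;z)|\Big)$$
is positive and harmonic on $\operatorname{Im}z>y/2$. Harnack's inequality in this half-plane gives
$$U(E+iy)\ge\frac{y/2}{y'-y/2}\,U(E+iy')\ge\frac{yN}{20qy'}.$$
If $y'=y$, then $yN/y'=N\ge q^5$. If $y'=s$, then $y^{-\gamma}<N_0$ and (12) give $yN\ge y^{1-\gamma}/2\ge q^5s$. In both cases $U(E+iy)\ge q^4/20$. By (2),
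$$\Phi_N\le Cy^{-4}e^{-q^4/10}=O(y^R).\qquad∎$$

## 7. Proofs of Theorem 3 and Corollary 4

**Dimensions.** The lower bound is Theorem 2, and is trivial if $\beta=0$. The upper bound is trivial if $\beta=\infty$, so let $\beta<\infty$. Take $S$ and $\gamma$ as in Proposition 7. We show that $d\le\gamma$ $\mu_0$-a.e. on $S$, using higher-order Poisson kernels in the spirit of [JLT].

Let $N=\lceil y^{-\gamma}\rceil$. Let $\mu^N$ be the spectral measure of $\delta_0$ for $H_{[-N,N]}$, with Borel transform $g^N$. Fix an integer $r\ge2$. Proposition 7 with $R=4$ and the resolvent identity give
$$|g_0(E+ily)-g^N(E+ily)|\le Cy\qquad(E\in S,\ l=1,\dots,r).$$
Let $\psi(x)=\prod_{l=1}^r(1+x^2/l^2)^{-1}$. By partial fractions, $\psi((x-E)/y)$ is a fixed linear combination of the functions $y\operatorname{Im}(x-E-ily)^{-1}$. Hence
$$\mu_0([E-y,E+y])\le C\int\psi\Big(\frac{x-E}y\Big)d\mu^N(x)+Cy^2.$$
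If $\operatorname{dist}(E,\operatorname{supp}\mu^N)\ge y^{1-1/r}$, the right side is $O(y^2)$.

By (F1), $\mu_0$-a.e. $E\in S$ belongs to one of the sets
$$X_i=\{E\in S:\ \mu_0([E-y,E+y])\ge y^{3/2}\text{ for all }y<1/i\}.$$
For small $y$, the set $X_i$ is therefore covered by $2N+1$ intervals of radius $y^{1-1/r}$. Its upper box dimension is at most $\gamma/(1-1/r)$. Letting $r\to\infty$ and using (F1) proves the claim.

Replacing $\theta$ by $\theta+\alpha$ treats $\mu_1$, and this shift preserves (P) and (N). For each rational $\gamma$, countably many intervals $S$ cover $\{E:L(E)>(1-\gamma)k(E)\beta\}$. The upper bound on $d$ follows.

**Transport.** Let $\sup_\Sigma(1-L/(k\beta))_+<\gamma<1$. Finitely many intervals $S$ from Proposition 7 cover a neighbourhood $W$ of $\Sigma$. By Parseval's identity, the time-averaged moment equals
$$\frac1{\pi T}\int_{\mathbb R}\sum_m|m|^p|G(m,0;E+i/T)|^2dE.$$
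The sites $|m|<T^\gamma$ contribute at most $T^{\gamma p}$. The range $E\in W$, $T^\gamma\le|m|\le T^2$ contributes $O(1)$, by Proposition 7 with $R\ge2p$. The rest contributes $O(1)$ by (F2). Hence $\mathcal T^+(p)\le\gamma$. If no such $\gamma$ exists, the upper bound is (F6).

The lower bound follows from (F6), Theorem 2 and the continuity of $L$, once we know that $\operatorname{supp}\mu_0=\Sigma$. Suppose $\mu_0$ vanishes on an open interval. Then $-1/g_0=r_0^++(-r_0^-)$ continues meromorphically across it with real values. The same is then true of the two Herglotz summands. So neither half-line operator has essential spectrum in the interval. Since $\sigma_{\rm ess}(H)=\Sigma$ by recurrence of the rotation, the interval misses $\Sigma$. Theorem 3 is proved. ∎

**Proof of Corollary 4.** Suppose $v$ and $w$ are trigonometric polynomials of degree at most $m$. Conjugating $D^E(x+ih)$ by a constant diagonal matrix makes its norm $O(e^{2\pi mh})$ as $h\to\infty$. So $\chi(E,h)\le2\pi mh+C$, and convexity gives $\omega\le m$.

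Both models in the corollary thus have $k=1$, and both are symmetric. For the almost Mathieu operator, $L=\ln\lambda$ on $\Sigma$ [BJ]. If $L>0$, apply Theorem 3. If $L=0<\beta$, apply Theorem 2, (F1) and (F6). Lemma 5 gives the statement for $\dim_{\rm spe}$. ∎

**Optimality of Theorem 1.** Given $0<\Gamma<\beta$, take an almost Mathieu operator with $\ln\lambda$ slightly below $\Gamma$ and $\beta(\alpha)$ slightly above $\beta$. It satisfies the hypotheses on its whole spectrum, with $\Lambda=0$, $\Lambda_0=\Gamma$ and any $\delta$. By Corollary 4, its dimension is arbitrarily close to $1-\Gamma/\beta$.

**The factor $k$ in Theorem 3 cannot be removed.** The potential $2\lambda\cos2\pi kx$, with $\lambda>1$ and $w=1$, gives the almost Mathieu operator with frequency $k\alpha$. If the limit superior defining $\beta(\alpha)$ is attained along denominators divisible by $k$, then $\beta(k\alpha)=k\beta(\alpha)$. Corollary 4 then gives $d=(1-L/(k\beta(\alpha)))_+$ for a.e. $\theta$.
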